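# Segre varieties and Grassmannians are asymptotically nondefective

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baur–Draisma–de Graaf conjecture on secant varieties for all but finitely many Grassmannians. We also prove that there is an absolute constant $C$ such that a Segre variety of affine dimension $e$, in a tensor space of dimension $N\ge Ce^2$, has no defective secant variety. In both cases the generic rank is exactly $\lceil N/e\rceil$.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset V$ be an irreducible closed cone, with $e=\dim X$ and $N=\dim V$. Let $\sigma_r(X)$ be the closure of the set of sums of $r$ points of $X$. We call $X$ *nondefective* if
$$\dim\sigma_r(X)=\min(re,N)\quad\text{for every }r .$$

For the Segre cone of rank-one tensors of format $a_1\times\dots\times a_k$, we have $N=\prod a_i$ and $e=1+\sum(a_i-1)$. Abo, Ottaviani and Peterson [AOP1] proposed a list of the defective formats with $k\ge3$: the unbalanced formats, $3\times4\times4$, $3\times n\times n$ with $n$ odd, and $2\times2\times n\times n$.

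For the cone over $\mathrm{Gr}(k,n)$ in $\Lambda^k\mathbb C^n$, we have $N=\binom nk$ and $e=k(n-k)+1$. Baur, Draisma and de Graaf [BDG] conjectured that for $3\le k\le n/2$ only $\mathrm{Gr}(3,7)$, $\mathrm{Gr}(4,8)$ and $\mathrm{Gr}(3,9)$ are defective.

**Previous results.**

- Strassen [St] treated three-factor formats satisfying divisibility conditions. Lickteig [Li] settled $n\times n\times n$, and Catalisano, Geramita and Gimigliano [CGG] settled $2\times\dots\times2$.
- For $n\times\dots\times n$, [AOP1] leaves up to about $n$ values of $r$ undecided.
- For Grassmannians the conjecture is known for small $n$ [BDG] and for $r\le12$ [Bo]. For $\mathrm{Gr}(3,n)$, [AOP2] leaves about $n/3$ values of $r$ undecided.
- The best general result is due to Taveira Blomenhofer and Casarotti [BC1]. For an invariant cone in an irreducible representation, $\sigma_r(X)$ has the expected dimension when $|r-N/e|\ge e$.

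The general results thus leave an interval around $N/e$ open, and the generic rank lies in that interval. We close it.

**Theorem A.** *There is an absolute constant $C$ such that every Segre variety with $N\ge Ce^2$ is nondefective.*

**Theorem B.** *Only finitely many Grassmannians $\mathrm{Gr}(k,n)$ with $3\le k\le n/2$ are defective. None of them has $k\ge17$.*

**Theorem C.** *Let a connected algebraic group act irreducibly on $V$ and preserve $X$. If $X$ satisfies the local condition (T) of §3 and $N\ge45e^3$, then $X$ is nondefective.*

Square matrices show that the exponent $2$ in Theorem A is optimal. The theorem gives the generic rank $\lceil abc/(a+b+c-2)\rceil$ whenever $a\le b\le c\le ab/(9C)$. It covers all but finitely many formats $n\times\dots\times n$ with at least three factors. For fixed $k\ge3$, the proportion of formats in $[2,n]^k$ that it covers tends to $1$.

By [MM, Theorem 1.5], in the nondefective cases of Theorems A and B a general tensor of rank $r\le N/e-1$ has a unique decomposition. The constants are effective, but we have not computed $C$. We do not settle the finitely many remaining Grassmannians or the Segre formats with $N<Ce^2$.

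**Method.** The key idea comes from the work of Coskun, Huizenga and Smith on kernel bundles [CHS, §2], and has a precursor in [HL]. One stratifies the kernel vectors of a general map by the span of their entries. Strict expansion of subspaces ("strong Kronecker stability") then forces maximal rank. We prove a version of this principle modulo a given configuration of subspaces (§5) and apply it to the blocks of a degeneration. The rounding errors between blocks are absorbed by colliding tangent spaces in threes (§3).

## 2. Nearly maximal rank

Let a connected group $G$ act irreducibly on $V$. A *family* is an irreducible $G$-stable variety of nonzero subspaces of $V$ of a fixed dimension. A *configuration* is a finite list of independently chosen general members of families.

The *weight* $\omega$ of a configuration is the sum of the dimensions of its members. Its *rank* is the dimension of their sum. It is *independent* if the rank is $\omega$, *spanning* if the rank is $N$, and of *maximal rank* in either case. Replacing members by limits of members cannot increase the rank.

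By Terracini's lemma, $X$ is nondefective if $r$ general tangent spaces have maximal rank for $r=\lfloor N/e\rfloor$ and $r=\lceil N/e\rceil$. We call these values of $r$ *critical*.

The next lemma is the stationarity argument of Ådlandsvik and Nenashev, as developed in [BC1, BC2].

**Lemma 1.** *Fix finitely many families, of subspaces of dimensions $d_i$, and put $\Omega=(\max d_i)\sum d_i$. Let $\mathbf m$ be the configuration with $m_i$ members of the $i$-th family, and let $\mathbf 1=(1,\dots,1)$.*

*(a) If $|\omega-N|>\Omega$, then $\mathbf m$ has maximal rank. Its rank is always at least $\min(\omega,N)-2\Omega$.*

*(b) Let $1\le j\le\min d_i$. If $\mathbf m+j\mathbf 1$ is not spanning, then $\mathbf m$ has rank at most $N-j^2/2$. If $\mathbf m$ is not independent, then the weight of $\mathbf m+j\mathbf 1$ exceeds its rank by at least $j^2/2$.*

*Proof.* Let $M$ be the sum of the members of $\mathbf m$. Put $h_i(\mathbf m)=\dim(S\cap M)$, where $S$ is a further general member of family $i$.

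Suppose that $\mathbf m'\ge\mathbf m$, that $m'_l>m_l$ whenever $m_l>0$, and that $0<h_i(\mathbf m)=h_i(\mathbf m')$. Then $S\cap M$ is unchanged when we add a general member of a family occurring in $\mathbf m$. It is therefore unchanged when we replace one member by another general one. Replacing all members in turn shows that $S\cap M$ depends only on $S$. As $S$ varies, these intersections span a nonzero submodule contained in $M$. Hence $M=V$.

So a positive $h_i$ increases strictly at each such step until the configuration spans. Also, $h_i=d_i$ holds exactly for spanning configurations.

Let $d=\max d_i$. If $\mathbf m$ is not spanning, it follows that all $h_i$ vanish at $\max(\mathbf m-d\mathbf 1,0)$. That configuration is then independent, so $\omega-\Omega<N$. If $\omega<N-\Omega$, the same argument applied to $\mathbf m+d\mathbf 1$ shows that $\mathbf m$ is independent. The rank bound in (a) follows by discarding members.

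In the first case of (b), $d_i-h_i(\mathbf m+l\mathbf 1)\ge j-l+1$ for $1\le l\le j$. In the second, there is an $i$ with $h_i(\mathbf m+l\mathbf 1)\ge l+1$ for $0\le l<j$. Summing over $l$ gives both claims. ∎

## 3. Three colliding tangent spaces

We say that $X$ satisfies **(T)** if $e\ge3$ and there is a holomorphic germ $\varphi:(\mathbb C^{e-1},0)\to X$ for which the following $3e+1$ vectors, evaluated at $0$, are linearly independent:
$$\partial_1^i\partial_2^j\varphi\quad(i+j\le3),\qquad \partial_l\varphi,\ \ \partial_1\partial_l\varphi,\ \ \partial_2\partial_l\varphi\quad(3\le l\le e-1).$$
Let $Z^+$ be their span. Let $Z^-$ be the span of those of order at most two, so that $\dim Z^-=3e-3$.

Collisions of double points are a familiar tool; see [Ga]. We use the freedom in the limit.

**Lemma 2.** *Suppose that $s$ tangent spaces and $t$ translates of $Z^-$ form an independent configuration, and that $s$ tangent spaces and $t$ translates of $Z^+$ form a spanning one. Then $s+3t$ general tangent spaces have maximal rank.*

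*Proof.* We first show that a general hyperplane of $Z^+$ containing $Z^-$ is a limit of sums of three tangent spaces.

Take a triangle $p_1,p_2,p_3$ in the plane of the first two coordinates. At each $\varepsilon p_i$, the span of $\varphi$ and its first derivatives is a tangent space or a limit of tangent spaces. As $\varepsilon\to0$, the vectors $\partial_l\varphi(\varepsilon p_i)$ with $l\ge3$ give $\partial_l\varphi$, $\partial_1\partial_l\varphi$ and $\partial_2\partial_l\varphi$ in the limit.

The remaining vectors come from applying nine functionals to $\varphi(\varepsilon x_1,\varepsilon x_2,0)$, namely the value and first derivatives at the $p_i$. On polynomials of degree at most three, their common kernel is spanned by the equation $g$ of the triangle. So every functional on that space which kills $g$ is a combination of them.

Each coefficient of degree at most two can be corrected by cubic coefficients so as to kill $g$. This gives the rest of $Z^-$ in the limit. The combinations of cubic coefficients that kill $g$ give the hyperplane of $Z^+/Z^-$ determined by the leading form of $g$. That form can be any binary cubic with distinct roots, which proves the first claim.

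Now let $M$ be the sum of the $s$ tangent spaces and of general translates $g_1Z^-,\dots,g_tZ^-$. By what we just proved, we may add three general vectors from each $g_iZ^+$.

Let $\rho(j)$ be the dimension of the sum of $j$ of the spaces $g_iZ^+$ in $V/M$. By symmetry it does not depend on which $j$ are chosen, and by submodularity it is concave. Rado's theorem [Ra] says that general vectors chosen from subspaces $P_1,\dots,P_n$ span a space of dimension
$$\min_I\Big(\dim\sum_{i\in I}P_i+n-|I|\Big).$$
So our $3t$ vectors span a subspace of $V/M$ of dimension
$$\min_{0\le j\le t}\big(\rho(j)+3(t-j)\big)=\min(3t,\dim V/M).\qquad∎$$

**Proof of Theorem C.** Let $r$ be critical and put $t=12e^2+8e+1$. Since $e\ge3$, we have $3t\le45e^2\le r$. Put $s=r-3t$. The two configurations in Lemma 2 have weights $re-3t$ and $re+t$. Since $|re-N|<e$ and $\Omega\le(3e+1)(4e+1)=t-e$, Lemma 1(a) verifies the hypotheses of Lemma 2. ∎

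**Lemma 3.** *Condition (T) holds for Segre varieties with three factors of dimension at least $3$, or with five factors of dimension at least $2$. It holds for $\mathrm{Gr}(k,n)$ if $k\ge3$ and $n-k\ge6$.*

*Proof.* Identify $V$ with a commutative graded algebra $\mathcal A$ so that the standard chart is $\exp:\mathcal A_1\to\mathcal A$. For Segre varieties, $\mathcal A=\bigotimes(\mathbb C\oplus V_i')$ with $V_i'^2=0$. For Grassmannians, $\mathcal A=\bigoplus_j\Lambda^j\mathbb C^k\otimes\Lambda^j\mathbb C^{n-k}$. We need a plane $\Pi\subset\mathcal A_1$ such that multiplication is injective on $\Pi\cdot\mathcal A_1\subset S^2\mathcal A_1$ and on $S^3\Pi$.

*Segre varieties.* Take $\Pi$ general. Each nonzero element of $\Pi$ involves at least three factors, and the dimensions of the projections of $\Pi$ to the $V_i'$ sum to at least five.

A nonzero element of $\Pi\cdot\mathcal A_1$ killed by multiplication is a quadric in $\bigoplus S^2V_i'$ of some rank $\ell\le4$. Its support is an $\ell$-dimensional direct sum of subspaces of the $V_i'$. Since $\Pi^\perp$ is isotropic, the support meets $\Pi$ in dimension at least $\ell/2$. This contradicts the first property of $\Pi$ if $\ell\le2$, and the second if $\ell\ge3$.

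The coordinates of $x^3$, for $x\in\Pi$, are products of linear forms from three distinct factors. Under either hypothesis they span all binary cubics. This gives injectivity on $S^3\Pi$.

*Grassmannians.* Let $v_i$ be a basis of $\mathbb C^k$. Let $\Pi$ be spanned by $x=\sum_{i\le3}v_i\otimes f_i$ and $x'=\sum_{i\le3}v_i\otimes f_i'$, where the six vectors $f_i,f_i'$ are independent. Expanding $(\lambda x+\lambda'x')^3$ shows injectivity on $S^3\Pi$.

Suppose $xu+x'u'=0$, where $u=\sum v_j\otimes u_j$ and $u'=\sum v_j\otimes u_j'$. Put $F_i=\langle f_i,f'_i\rangle$ and apply Cartan's lemma to the coefficient of $v_i\wedge v_j$. For $j>3$ it gives $u_j,u_j'\in F_1\cap F_2=0$. For $j\le3$ it gives $u_j,u_j'\in\bigcap_{i\ne j}(F_i+F_j)=F_j$.

Let $m_j$ be the $2\times2$ matrix expressing $u_j,u_j'$ in terms of $f_j,f_j'$. The same coefficients give $m_j=-m_i^{\mathsf T}$ for $i\ne j$. So the three matrices are equal and skew. Thus $(u,u')$ is a multiple of $(x',-x)$, which is the trivial relation. ∎

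**Proof of Theorem B for $k\ge4$.** For $4\le k\le6$, $N$ grows at least like $n^4$, while $e\le6n$. For $7\le k\le n/2$ we have $N\ge\binom n7$ and $e\le n^2$. So Theorem C applies with finitely many exceptions. The inequality $N\ge45e^3$ holds for $(k,n)=(17,34)$. It persists when $n$ increases and under $(k,2k)\mapsto(k+1,2k+2)$. ∎

## 4. Monomial subspaces and splitting

From now on $X$ is a Segre variety or $\mathrm{Gr}(3,n)$ as in Lemma 3. The groups are the natural products of general linear groups.

Bases of the factors give a basis of *monomials* of $V$. A *fibre* is the subspace obtained from a monomial by letting one of its vectors range over the whole factor.

Choose bases so that the base point and $\Pi$ involve at most three basis vectors of each Segre factor, or nine basis vectors of $\mathbb C^n$. Call these vectors *marked*. Replace $Z^\pm$ by their limits under a general one-parameter subgroup of the diagonal torus. These limits are spanned by monomials, and it suffices to verify the hypotheses of Lemma 2 for them. They have the following property.

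**(P)** *Each monomial of the subspace contains at most one unmarked vector. If it contains one, the subspace contains the fibre obtained by varying that vector. In the Segre case there are exactly three fibres in the direction of each factor of dimension greater than $3$.*

To see this, note that before passing to the limit, $Z^-$ is spanned by the tangent space and its first derivatives along $\Pi$, and $Z^+=Z^-+\Pi^3$. Let $U$ be a factor and $U''$ the span of its unmarked vectors. Then
$$Z^\pm=Z_0^\pm\oplus U''\cdot\Theta\quad\text{and}\quad Z^\pm\supset U\cdot\Theta,$$
where the dot is the tensor or wedge product. Here $\Theta$ involves only marked vectors, and $Z_0^\pm$ involves no unmarked vector of $U$. In the Segre case with $U''\ne0$, condition (T) gives $\dim\Theta=3$. All of this passes to the limit.

The tangent space at the base point also satisfies (P), with one fibre in place of three.

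**Splitting** (compare [St, AOP1]). Partitioning the bases of the factors decomposes $V$ into *blocks*, which are tensor products of exterior powers of the parts. A monomial subspace is the direct sum of its *pieces* in the blocks.

The rank of a configuration of translates of monomial subspaces is at least the sum, over the blocks, of the ranks of the configurations of translates of their pieces. Indeed, we may specialize the translating elements to general block-diagonal ones. Before doing so, we may permute the bases separately for each member.

Now let $V=A\otimes W$, with $a=\dim A$, and let $D\ge9$. Call a configuration *$(J,D)$-bounded* if it consists of translates of at most $J$ different monomial subspaces, each of the form
$$(A\otimes\Theta)\oplus S_0,\qquad \dim\Theta\le J,\quad\dim S_0\le D,\quad S_0\subset A_0\otimes W,$$
where $A_0$ is spanned by at most nine basis vectors.

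**Lemma 4.** *There is $K=K(J)$ such that a $(J,D)$-bounded configuration has maximal rank if $|\omega-N|\ge K(a+D)D$.*

*Proof.* If $a\le2D$, apply Lemma 1(a). Otherwise split $A$ into parts of dimensions $a_i\in[D,2D]$. For each member, put $A_0$ inside one part, distributing the members of each kind in proportion to the $a_i$ up to rounding.

In block $i$, weight minus dimension equals $(a_i/a)(\omega-N)+O_J(D)$, while $\Omega=O_J(D^2)$. For large $K$, Lemma 1(a) shows that all blocks are independent or all are spanning. ∎

## 5. Strict expansion gives exact maximal rank

Let $V=A\otimes W$, and let $B$ be a vector space of dimension $b$. We consider two cases, each with a family of $d$-dimensional subspaces $E\subset W$.

- **Tensor case.** $W=B\otimes H$, where $H$ is a tensor product of one or more spaces. Here $E=B\otimes z$ with $z$ decomposable, and $d=b$.
- **Skew case.** $W=\Lambda^2B$. Here $E=\beta\wedge B$ and $d=b-1$.

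Take a $(J,D)$-bounded configuration together with $L$ general fibres $\alpha_l\otimes E_l$. Let $\omega$ be the total weight. Put $q=\sum\dim\Theta$, summed over the members of the bounded configuration, and put $f=\dim W-q$. Let $q_1$ and $q_2$ be the numbers of members with $\dim\Theta=1$ and $\dim\Theta\ge2$.

**Proposition 5.** *For each $J$ there is $\eta>0$ such that the whole configuration has maximal rank, provided that:*

1. *$1/\eta\le b\le\eta a$ and $b\le D\le\min(Ja,\eta f)$;*
2. *$|\omega-N|\le\eta af$ and $Ld\ge af/J$;*
3. *in the tensor case, $q_1\ge f/J$ and $q_2\le\eta q_1$; in the skew case, $|q-b^2/6|\le\eta b^2$.*

In this section, implied constants depend only on $J$, and $\eta$ is sufficiently small. Let $M$ be the sum of the bounded configuration, and let $Q\subset W$ be the sum of its spaces $\Theta$.

### Step 1. Subspaces $A\otimes R$ modulo $M$

Put $\nu=N-\omega+Ld$. Then $\nu=Ld+O(\eta af)$, and $\nu\le af$ because $\omega-Ld\ge aq$.

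Let $A'\subset A$ have dimension $a'\le a-9$. In $(A/A')\otimes W$, the bounded configuration maps to another $(J,D)$-bounded configuration, for which dimension minus weight equals $\nu-a'f$. The threshold in Lemma 4 is at most $\Delta=K(a+D)D=O(\eta af)$.

Taking $a'=0$ shows that the bounded configuration is independent. Thus $\dim V/M=\nu$ and $\dim Q=q$.

Taking $a'=a^-:=\lfloor(\nu-\Delta)/f\rfloor-9$ gives independence in the quotient. Hence $M\cap(A'\otimes W)=A'\otimes Q$.

Taking $a'=a^+:=\lceil(\nu+\Delta)/f\rceil$ gives $M+A'\otimes W=V$. If this $a^+$ exceeds $a-9$, we use $a^+=a$ instead.

In all cases
$$a^\pm f=Ld\,(1+O(\eta)).\tag{1}$$
For $Q\subset R\subset W$, put $\rho=\dim R/Q$ and $g=\dim(M+A\otimes R)/M$. The last two choices of $A'$ give
$$g\ge a^-\rho,\qquad \nu-g\le a^+(f-\rho).\tag{2}$$

### Step 2. Strict expansion

**Lemma 6.** *There is $\kappa=\kappa(J)>0$ with the following property. Let $R$ be spanned by $Q$ and by vectors from the $E_l$. Suppose $\dim(R\cap E_l)=u$ for all $l$, and put $v=d-u$. Then*
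$$\rho\ge(1+\kappa)\frac{uf}{d}\qquad\text{or}\qquad f-\rho\le(1-\kappa)\frac{vf}{d}.\tag{3}$$

*Proof in the tensor case.* The existence of $R\supset Q$ of a given dimension, with all $\dim(R\cap E_l)\ge u$, is a closed condition. So we may specialize $Q$, keeping its dimension, and we may specialize the $E_l$.

*A general expander* (compare [Re]). Suppose $R_0\subset B\oplus B$ meets each of eight general $b$-dimensional subspaces in dimension at least $u$. We claim that
$$\rho_0:=\dim R_0\ge2u+\tfrac12\min(u,v).\tag{4}$$
This is clear if $uv=0$. Otherwise, if (4) fails, then $\rho_0<5u/2$ and $\ell:=b+u-\rho_0>v/2$. Each of the eight Schubert conditions has codimension $u\ell$. The Grassmannian of possible $R_0$ has dimension $\rho_0(2b-\rho_0)=\rho_0(\ell+v)<7.5\,u\ell$. This contradicts generality.

*Realizing the expander.* Call two monomials of $H$ adjacent if they differ in one factor. Linear combinations of two adjacent monomials are decomposable.

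With $p=\dim H$, this graph contains a ladder with at least $p/3$ rungs. To build one, take two disjoint subsets, of equal and maximal size, of the basis of the first factor. Then take parallel Hamiltonian paths through the two corresponding sets of monomials.

Choose $\sigma=\lfloor f/(64Jb)\rfloor$ disjoint ladders with eight rungs each, and call them *clusters*. This is possible since $f\le pb$. By hypothesis 1, $\sigma$ is large.

For a cluster with rails $h_1,\dots,h_8$ and $h_1',\dots,h_8'$, take general $g_j\in GL(B)$. Define a map $B\otimes\langle h_j,h_j'\rangle_{j\le8}\to B\oplus B$ by
$$\beta\otimes h_j\mapsto(\beta,0),\qquad\beta\otimes h_j'\mapsto(0,g_j\beta).$$
Its kernel has a basis of $14b$ decomposable tensors. These have the form $\beta\otimes(h_j-h_{j+1})$ or $\beta\otimes(h'_j-\lambda h'_{j+1})$, where in the latter $\beta$ is a $\lambda$-eigenvector of $g_{j+1}^{-1}g_j$. The space $B\otimes(h_j+h_j')$ maps isomorphically to the graph of $g_j$.

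*Specializing $Q$.* Call $B\otimes h$ a *layer* when $h$ is a monomial. Use $14b\sigma\le q_1/4$ of the one-dimensional spaces $\Theta$ to span the kernels above. The clusters occupy at most $p/(4J)$ layers.

Group the larger spaces $\Theta$ of each kind into batches of $\lfloor b/J\rfloor$, with at most one incomplete batch. Using disjoint basis vectors of $B$, a batch fits independently into at most $J$ layers. All batches together need $O(q_2/b+1)=O(\eta q_1/b)$ layers, which is $O(\eta p)$. Fewer than $p/J$ layers are occupied at any stage. So a random permutation of the bases of the factors of $H$ puts the next batch into unoccupied layers with positive probability.

Use $O(\eta q_1)$ further one-dimensional spaces to fill these layers completely. Use the remaining ones to fill other layers outside the clusters, one layer at a time. There is room because $f\ge2b\sigma$.

Outside the clusters, at most one layer is now partly filled. The number $n_0$ of empty layers satisfies
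$$f/b-1\le2\sigma+n_0\le f/b.$$

*Specializing the $E_l$.* Since $L\ge af/(Jb)\ge5f/b$, we can include among the $E_l$ all the spaces $B\otimes(h_j+h_j')$, all empty layers and the partly filled layer. Intersect $R$ with each cluster and each layer, and apply (4). We obtain
$$\rho\ge u\Big(\frac fb-1\Big)+\frac\sigma2\min(u,v),\qquad f-\rho\le v\Big(\frac fb+1\Big)-\frac\sigma2\min(u,v).$$
This gives (3) with $\kappa=1/(512J)$.

*Proof in the skew case.* Here $f/d=(1/3+O(\eta))b$. Write $E_l=\beta_l\wedge B$. View $R^\perp$ as a space of alternating forms, of dimension $f-\rho$. Consider the closed cone of those $\beta\in B$ for which the map
$$R^\perp\to B^*,\qquad\psi\mapsto\psi(\beta,\cdot),$$
has rank at most $v$. It contains all the $\beta_l$.

For fixed $Q$, the space $R$ is determined by at most $b^2/2$ decomposable bivectors, hence by at most $b^3$ parameters. The $L$ vectors $\beta_l$ are general. So the cone has a component $\Gamma$ of codimension $\theta\le b^3/L=O(\eta b)$.

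Suppose first that $u\le0.7b$. Let $h(j)=\dim R\cap(B_j\wedge B)$ for a general $j$-dimensional subspace $B_j\subset B$. If $j>\theta$, every such subspace meets $\Gamma\setminus0$. We may therefore take $B_j=B_{j-1}+\mathbb C\beta$, with $\beta\in\Gamma$ and $B_{j-1}$ general and chosen independently. The space $R\cap(\beta\wedge B)$ has dimension at least $u$, so
$$h(j)-h(j-1)\ge\min(u,b-j).$$
For $j\le0.4b$ the right side is at least $6u/7$.

Take $j=\lfloor0.4b\rfloor$. The spaces $\Theta$ map to general translates in $\Lambda^2(B/B_j)$, which has dimension $(0.18+O(\eta))b^2$. By Lemma 1(a), $Q$ injects into this space. Hence $Q\cap(B_j\wedge B)=0$, and
$$\rho\ge h(j)\ge\tfrac67(j-\theta)u\ge0.34\,ub.$$

Suppose next that $u>0.7b$, so $v<0.3b$. Take a general $\beta\in\Gamma$. Let $R_1$ be the kernel of $\psi\mapsto\psi(\beta,\cdot)$ on $R^\perp$, and let $U\subset B$ be the annihilator of its image. Both have codimension at most $v$.

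The map has constant rank along $\Gamma$ near $\beta$, so its derivatives send the kernel into the image. Thus $\psi(T_\beta\Gamma,U)=0$ for $\psi\in R_1$. In particular $\psi$ vanishes on $T_\beta\Gamma\cap U$, which has codimension at most $\theta+v$.

Choose at most $\theta+v$ of the $\beta_l$ spanning a complement of that subspace. A form in $R_1$ that is killed by all of them is zero, and each of them imposes at most $v$ conditions. Hence
$$f-\rho\le v(1+\theta+v)\le0.31\,vb.$$
In both cases (3) holds with $\kappa=0.01$. ∎

### Step 3. The incidence count

Fix $M$. Let $\delta$ be the generic dimension of the kernel of the map
$$\bigoplus_lE_l\to V/M,\qquad(\xi_l)\mapsto\sum\alpha_l\otimes\xi_l.$$
Over a dense open set of tuples $(\alpha_l,E_l)$, these kernels form a vector bundle. Its total space is irreducible and is stable under permutations of the indices.

At a point of this space, put $R=Q+\langle\xi_1,\dots,\xi_L\rangle$. Restrict to the dense open set where $\rho$, $g$ and all $\dim(R\cap E_l)$ take their generic values. By symmetry the last numbers have a common value $u$. Put $v=d-u$.

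Now fix general $E_1,\dots,E_L$. The pairs $(\alpha,\xi)$ in our open set form a variety of dimension $La+\delta$. Some $\rho$ of the $\xi_l$ determine $R$, and each of the others lies in the $u$-dimensional space $R\cap E_l$. So the possible $\xi$ form a set of dimension at most $\rho d+(L-\rho)u$. For fixed $\xi$, the condition on $\alpha$ is linear of codimension $g$. Therefore
$$\delta+g\le Lu+\rho v.\tag{5}$$

If $u=0$, the general kernel vector is zero, and the configuration is independent.

If $u=d$, then (3) forces $R=W$, so $g=\nu$. Now (5) gives $\delta\le Ld-\nu$, and the configuration is spanning.

Suppose $0<u<d$. The first alternative in (3), together with (2) and (5), gives
$$(1+\kappa)(a^--d)f\le Ld.$$
Since $\delta\ge Ld-\nu$, inequality (5) also gives $Lv\le fv+\nu-g$. So the second alternative in (3), together with (2), gives
$$Ld\le df+(1-\kappa)a^+f.$$
But $df\le\eta af=O(\eta Ld)$, so both inequalities contradict (1) for small $\eta$. This proves Proposition 5. ∎

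## 6. Proof of Theorem A

Let $V=V_1\otimes\dots\otimes V_k$, with $a_1\ge\dots\ge a_k\ge2$. Let $r$ be critical, and put
$$A=V_1,\quad a=a_1,\quad y=e-a,\quad w=N/a,\quad\bar w=w-r.$$
We take $C$ large. Then $a_3\cdots a_k\ge C$, so $k\ge3$ and Lemma 3 applies. Moreover $w\ge Ce$, so $y\ge\log_2w$ is large. We also have
$$r\ge Ce-1,\qquad|\bar w-wy/e|<1,\qquad\bar w\ge Cy-1,\qquad|a\bar w-ry|<e.$$
If $a\le3$, then $e\le2k+1$ and $N\ge\max(2^k,C)$, so Theorem C applies. Assume $a>3$.

### Case 1: $w<y^{24}$

Concavity of the logarithm gives $\log a_i\ge\frac{a_i-1}{a_2}\log a_2$ for $i\ge2$. Summing, we see that $x=y/a_2\ge1$ satisfies $x\le24(1+\log_2x)$. Hence $y\le256a_2$.

Take $J=1000$ and the corresponding $\eta$ from Proposition 5. Put
$$h=\lceil2/\eta\rceil,\qquad t=\lfloor\eta r/8\rfloor,\qquad s=r-3t.$$
Consider either configuration of Lemma 2, and let $\omega$ be its weight.

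Split $V_2$ into $h$ nearly equal parts. Put the marked vectors of $V_2$ of each member into a single part, distributing the members of each kind proportionally. A part $B$ of dimension $b$ receives $s_B=sb/a_2+O(1)$ tangent spaces and $t_B=tb/a_2+O(1)$ copies of $Z^\pm$.

Consider the block $A\otimes B\otimes H$, where $H=V_3\otimes\dots\otimes V_k$. The tangent spaces placed in other parts give $L=s-s_B\ge r/2$ fibres in direction $B$. By (P), all other pieces form a $(J,3y+1)$-bounded configuration with
$$q_1=s_B,\qquad q_2=t_B,\qquad q=s_B+3t_B,\qquad f=\bar wb/a_2+O(1).$$
In this block, weight minus dimension equals
$$(b/a_2)(\omega-N)+O(e).\tag{6}$$

We check the hypotheses of Proposition 5 for large $C$.

1. We have $b\sim a_2/h$, $a\ge a_2\ge y/256$ and $f\ge Cy/(2h)$, with $y$ large.
2. We have $af\sim ryb/a_2\le256rb$, while $Lb\ge rb/2$. Also (6) is $O(r)$, which is $o(af)$.
3. We have $\bar w/r\sim y/a\le256$, $s\ge r/2$ and $t\le\eta s/4$.

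So every block has maximal rank. Finally, $\omega-N\le e-3t$ for $Z^-$, and $\omega-N\ge t-e$ for $Z^+$. Since $t\ge\eta Ce/16$, for large $C$ the quantity (6) is negative in every block for $Z^-$ and positive in every block for $Z^+$. Lemma 2 applies.

### Case 2: $w\ge y^{24}$

The configurations of Lemma 2 are $(3,3y+1)$-bounded. By Lemma 4 its hypotheses hold for some $t=O(ey)$, provided $r\ge3t$. So we are done unless $N=O(e^2y)$.

In the remaining situation, $\bar w\le Ny/(ae)+1=O(y^3)$. Thus $y\le\bar w\le y^4$. From $e\ge wy/(\bar w+1)$ we also get $a\ge y$.

Write $V=A\otimes W$ and take general points $\alpha_i\otimes z_i\in X$ for $i\le r$. Put $\overline W=W/\langle z_1,\dots,z_r\rangle$, which has dimension $\bar w$. Let $\overline T_i$ be the tangent space at $z_i$ to the Segre cone in $W$, modulo $z_i$. It has dimension $y$. The sum of the tangent spaces to $X$ contains $A\otimes\langle z_1,\dots,z_r\rangle$. So it suffices to prove maximal rank for
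$$\bigoplus_{i\le r}\alpha_i\otimes\overline T_i\to A\otimes\overline W.\tag{7}$$

Split $A$ into parts of dimension $y$ and one part of dimension in $[y,2y)$. Specialize each $\alpha_i$ into one part. For a part of dimension $a_0$, the number $a_0\bar w/y$ is an integer, except possibly for one part. If $ry\le a\bar w$, we can therefore give each part at most $\lfloor a_0\bar w/y\rfloor$ points. Otherwise we can give each part at least $\lceil a_0\bar w/y\rceil$ points.

By symmetry and semicontinuity, it remains to prove the following.

**Claim.** *Let $y\le a_0<2y$, and let $s$ be the floor or the ceiling of $a_0\bar w/y$. There are independent decomposable $z_1,\dots,z_r$ such that $\bigoplus_{i\le s}\alpha_i\otimes\overline T_i\to\mathbb C^{a_0}\otimes\overline W$ has maximal rank for general $\alpha_i$.*

Note that $\bar w\le s\le2y^4$. Each factor of $W$ has dimension at most $y$. So we can divide the factors into three groups, each with at least $y^7$ monomials, and write the monomials of $W$ as triples. As before, monomials are adjacent if they differ in one factor.

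In each group, greedily choose $s$ monomials at mutual distance at least $3$. Choose $\bar w$ further monomials, different from these and from their neighbours. This is possible since $s(y+1)^2+\bar w\le y^7$. Combining the three groups gives $s$ *centres* $(x_1,x_2,x_3)$ and $\bar w$ *hubs* $(h_1,h_2,h_3)$.

Assign a different colour to each hub. Colour the $sy$ neighbours of the centres by cycling through the $\bar w$ colours, one centre after another. The $y$ neighbours of any one centre receive distinct colours.

Suppose a neighbour $(x_1',x_2,x_3)$ has the colour of the hub $(h_1,h_2,h_3)$. Give that colour to the three connected sets
$$(x_1',*,x_3),\qquad(x_1',h_2,*),\qquad(*,h_2,h_3).$$
Treat neighbours in the other two groups by permuting the indices cyclically.

This colouring is consistent. Call the values $x_i'$ and $h_i$ *special*. Each special value occurs as a fixed coordinate only in sets of one colour. In every set, the coordinate cyclically preceding the star is special. Two sets that meet therefore share a fixed special coordinate, and so have the same colour. No centre is coloured, and each colour class is connected through its hub.

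Let the $z_i$ be the uncoloured monomials, starting with the centres, together with the differences along the edges of a spanning tree of each colour class. These are $w-\bar w=r$ independent decomposable tensors.

The colours now form a basis of $\overline W$. For $i\le s$, the space $\overline T_i$ is identified with the span of the colours of the neighbours of $z_i$. The map in the Claim thus splits according to colours. Each colour is used at most $a_0$ times if $s$ is the floor, and at least $a_0$ times if $s$ is the ceiling. General $\alpha_i$ give injectivity in the first case and surjectivity in the second. This proves the Claim and Theorem A. ∎

## 7. Proof of Theorem B for $k=3$

Here $e=3n-8$, and the critical values satisfy $r\sim n^2/18$.

**Lemma 7.** *There is $\tau\in(0,1/100)$ with the following property. For each $\lambda>0$ and all large $n$, consider a configuration of tangent spaces and at most $2\tau n^2$ translates of $Z^-$ (or of $Z^+$). If $|\omega-N|\le e$, then its rank is at least $N-\lambda n^2$.*

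*Proof.* We choose constants in the following order: a large absolute $J$; the corresponding $\eta$; $h=\lceil2/\eta\rceil$; a small $\tau$; and an integer $m$, large in terms of $\eta$ and $\lambda$. Errors written $O(n)$ may depend on all of these.

Split $\mathbb C^n$ into $m$ nearly equal parts $U_i$. The blocks are $\Lambda^3U_i$, $U_j\otimes\Lambda^2U_i$ and $U_j\otimes U_i\otimes U_l$.

Subdivide each $U_i$ into $h$ nearly equal parts. In each block of the last two types, put $A=U_j$ and split $U_i$ according to this subdivision. The resulting blocks, which we call *mixed*, have the form $A\otimes\Lambda^2B$ or $A\otimes B\otimes H$, with $b\sim a/h$.

Distribute the members among the ways of placing their nine marked vectors in the $mh$ small parts. Use the proportions given by a uniformly random permutation of the basis, up to rounding. Permutations act transitively on monomials, so each block has weight equal to its dimension plus $O(n)$.

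By (P), the piece of a member in a given block depends, up to permutation, only on which marks lie in which factor of that block. So the number of kinds of pieces is bounded by an absolute constant. In a mixed block, $\dim\Theta\le\binom92$, and the pieces form a $(J,100a)$-bounded configuration.

Fix a monomial $\mu$ of a mixed block. A monomial tangent space containing $\mu$ is based at $\mu$, or at a monomial obtained by replacing one of the three vectors of $\mu$. The three positions occur equally often. With probability $1-O(1/m)$, the new vector lies in a part $U_l$ not involved in the block. In that event the piece is a single fibre, in the direction of the replaced vector.

So single fibres in each of the three positions carry a fraction $1/3+O(\tau+1/m)$ of the weight of the block. All other pieces carry a fraction $O(\tau+1/m)$. These implied constants are absolute. Taking the $B$-fibres as the spaces $\alpha_l\otimes E_l$, we obtain
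$$q,\,q_1=\big(\tfrac13+O(\tau+\tfrac1m)\big)\dim W,\qquad q_2=O(\tau+\tfrac1m)\dim W,\qquad Ld\ge\tfrac14a\dim W.$$
Since $\dim W$ grows like $n^2$, all hypotheses of Proposition 5 hold for small $\tau$, large $m$ and large $n$. Each mixed block therefore has rank equal to its dimension minus $O(n)$.

In a block $\Lambda^3U_i$, every piece has dimension at most $36\dim U_i+84$. By Lemma 1(a), the rank falls short of the dimension by at most $K(n/m)^2+O(n)$, with $K$ absolute.

The total shortfall is at most $Kn^2/m+O(n)$. This is less than $\lambda n^2$ for suitable $m$ and large $n$. ∎

Now let $r$ be critical and $n$ large. Put
$$t=\lfloor\tau n^2\rfloor,\qquad s=r-3t,\qquad j=\lfloor\tau n/20\rfloor,\qquad\lambda=\tau^2/1000.$$
Then $\lambda n^2<j^2/2$ and $j(4e+1)\le0.6\,\tau n^2$.

The configuration of $s+j$ tangent spaces and $t+j$ translates of $Z^-$ has weight less than $N$. Add tangent spaces until the weight lies in $(N-e,N]$, and apply Lemma 7. The weight exceeds the rank by less than $j^2/2$, and the same was true before the addition. By Lemma 1(b), $s$ tangent spaces and $t$ translates of $Z^-$ are independent.

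The configuration of $s-j$ tangent spaces and $t-j$ translates of $Z^+$ has weight greater than $N$. Remove tangent spaces until the weight lies in $[N,N+e)$, and apply Lemma 7. The rank exceeds $N-j^2/2$, and the same was true before the removal. By Lemma 1(b), $s$ tangent spaces and $t$ translates of $Z^+$ span $V$.

Lemma 2 now shows that $\mathrm{Gr}(3,n)$ is nondefective for all large $n$. Together with §3, this proves Theorem B. ∎
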